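# On the Critical Behavior at the Mobility Edge of Large Dilute Wigner Random Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study dilute Wigner matrices whose mean number $\rho$ of non-zero elements in a row stays fixed as the dimension grows. These elements have a smooth density with compact support away from zero. For large $\rho$ there is exactly one positive mobility edge $E_c$. Our main result is that the typical local density of states vanishes there as
$$\exp\{-(C_*+o(1))/\sqrt{E_c-E}\},$$
and we identify $C_*$. This is the essential singularity predicted by Fyodorov and Mirlin in 1991. On the localized side, the Green function remains square summable up to and including $E_c$.

We prove the same statements at the band center of the Anderson model with Cauchy potential on a regular tree of any branching number. The proof rests on an exact identity for averages of eigenfunctions of the hyperbolic Laplacian.

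*Running title:* Mobility Edge of Dilute Wigner Matrices

## 1. Introduction

Wigner's semicircle law [W] describes the spectrum of a large symmetric random matrix on the global scale, and Soshnikov [So] showed that the behavior at its border is universal. The dilute version of the ensemble, with about $\rho$ non-zero elements in each of the $n$ rows, came from the physics of disordered systems [RB]. Khorunzhiy [Kh] obtained a universal bound on its spectral norm for $\rho\ge n^{2/3+\delta}$, and asked what happens at the border under stronger dilution. For growing $\rho$ much is now known. The Tracy–Widom law holds after a random shift when $\rho\ge n^{\delta}$ [HY], and eigenvalues detach from the semicircle when $\rho$ is a small enough multiple of $\log n$ [ADK].

For fixed $\rho$ the limiting eigenvalue distribution [KSV, BL] has unbounded support. The border that remains is the mobility edge $E_c$, which separates extended states from localized ones. Abou-Chacra, Anderson and Thouless [AAT] proposed a linear criterion for its position on a tree.

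The behavior near $E_c$ is a nonlinear problem. It was treated by supersymmetry by Efetov [Ef] and Zirnbauer [Z] for sigma models, and by Mirlin and Fyodorov for the Anderson model on a tree [MF] and for sparse matrices [FM]. These works predict a transition without a power law:

- on the extended side, the typical local density of states vanishes as $\exp\{-C/\sqrt{E_c-E}\}$;
- on the localized side, the states do not spread out as $E_c$ is approached.

A different exponent was later proposed in [KAI], while the computations of [TM] support the original one.

The rigorous theory has concerned the two phases and their location. For the Anderson model on trees, localization was proved in [AM] and extended states in [Kl]. Aizenman and Warzel [AW] found complementary criteria for the two phases, which leave out the critical case. Mobility edges at large degree were studied in [Ba, AL, LL], and for Lévy matrices in [ABL]. For Poisson trees of large mean degree, extended states were obtained in [AB]. To our knowledge, the predicted critical behavior has not been proved in any of these models.

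In this paper we prove both predictions. Section 2 contains the results. In Section 3 we introduce the tools and state the lemmas that we need. Section 4 gives the proofs of the theorems. The lemmas are proved in Sections 5 and 6, and Section 7 discusses what remains open.

## 2. Main results

Let $H^{(n,\rho)}$ be the real symmetric matrix with zero diagonal and
$$H^{(n,\rho)}_{ij}=\rho^{-1/2}a_{ij}b_{ij},\qquad 1\le i<j\le n. \tag{2.1}$$
All the variables are independent. The $b_{ij}$ are Bernoulli with mean $\rho/n$, where $\rho>1$ is fixed, and the $a_{ij}$ are copies of a variable $a$. We assume that **$a^2$ has a $C^\infty$ density supported in an interval $[b_-,b_+]\subset(0,\infty)$.**

Let $z=E+i\eta$ with $\eta>0$. As $n\to\infty$, the resolvent element $(\sqrt\rho\,H^{(n,\rho)}-z)^{-1}_{11}$ converges in law to
$$g(z)=\langle\delta_o,(A-z)^{-1}\delta_o\rangle .$$
Here $A$ is the weighted adjacency operator of the Galton–Watson tree with root $o$ and Poisson($\rho$) offspring. It is almost surely essentially self-adjoint (see [BL, Bo]). The Green functions $g_x$ of the subtrees of descendants satisfy
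$$-1/g_x=z+\sum_{x'\text{ child of }x}a_{x'}^2\,g_{x'} .$$
We call this *model W*. Since $g(-\bar z)=-\overline{g(z)}$, we consider only $E>0$. We write $\mathbf P_\infty$ for the law conditioned on the tree being infinite.

**Theorem 2.1.** *For all sufficiently large $\rho$ there exist $E_c=\rho\,\mathbf E|a|+O(1)$ and $C_*\in(0,\infty)$ such that the following holds under $\mathbf P_\infty$.*

*(i) If $0<E<E_c$, the family $\log\operatorname{Im}g(E+i\eta)$, $0<\eta\le1$, is tight.*

*(ii) For any $E_1>E_c$, the family $\log\big(\eta^{-1}\operatorname{Im}g(E+i\eta)\big)$, $E_c\le E\le E_1$, $0<\eta\le1$, is tight.*

*(iii) As $E\to E_c$ and $\eta\downarrow0$ in an arbitrary manner,*
$$\frac{-\log\operatorname{Im}g(E+i\eta)}{\min\big\{\log(1/\eta),\ C_*/\sqrt{(E_c-E)_+}\big\}}\longrightarrow1\quad\text{in probability}. \tag{2.2}$$

*In particular, as $E\uparrow E_c$ through the full-measure set of energies at which $g(E+i0)$ exists almost surely,*
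$$\sqrt{E_c-E}\ \log\operatorname{Im}g(E+i0)\longrightarrow-C_*\quad\text{in probability}. \tag{2.3}$$

The method also applies to the Anderson model, which we call *model A*. Here every vertex has exactly $\rho\ge2$ children, the weights equal 1, and a potential $\gamma\omega_x$ with $\gamma>0$ is added to $A$. The $\omega_x$ are independent, with a common positive $C^1$ density $f$ such that $f(t)+|f'(t)|\le C/(1+t^2)$. The Gaussian and Cauchy laws are examples.

**Theorem 2.2.** *Consider model A with Cauchy potential, any $\rho\ge2$, and $E=0$. There exist $\gamma_c,C_*\in(0,\infty)$ such that statements (i)–(iii) hold for $g(i\eta)$, with $\gamma$ and $\gamma_c$ in the roles of $E$ and $E_c$.*

*Remarks.*

1. By (i) and (ii), the absolutely continuous part of the spectral measure of model W at the root has essential support $[-E_c,E_c]$, $\mathbf P_\infty$-almost surely.

2. We have $\eta^{-1}\operatorname{Im}g=\sum_x|(A-z)^{-1}_{ox}|^2$, and this sum increases as $\eta\downarrow0$. Its limit is infinite for $0<E<E_c$. By (ii) it is finite at $E_c$ and tight as $E\downarrow E_c$. In this sense the transition is discontinuous from the localized side.

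Both theorems follow from a statement valid for every $\rho>1$. We write the two models in the common form
$$\Gamma_x=v_x+i\eta'+\sum_{x'\text{ child of }x}Y_{x'},\qquad Y_x=-\beta_x/\Gamma_x, \tag{2.4}$$
with the following dictionary.

| | $\Gamma_x$ | $v_x$ | $\beta_x$ | $\eta'$ | $\hat N$ |
|---|---|---|---|---|---|
| W | $-1/(Eg_x)$ | $1$ | $a_x^2/E^2$ | $\eta/E$ | Poisson($\rho$) |
| A | $-1/g_x$ | $E-\gamma\omega_x$ | $1$ | $\eta$ | $\rho-1$ |

The variable $\hat N$ counts the siblings of a typical child. Let $\xi$ be a standard Cauchy variable. With all ingredients independent, set
$$\hat\Gamma=v+i\eta'+\sum_{j\le\hat N}Y_j,\qquad V=\operatorname{Re}\hat\Gamma+\xi\,(\operatorname{Im}\hat\Gamma-\eta'),\qquad Mu=V-\beta/u .$$
Thus $M$ is a random real Möbius map. Its spherical derivative is $M^\#(u)=|M'(u)|(1+|u|^2)/(1+|Mu|^2)$. On continuous functions on the circle $\hat{\mathbb R}=\mathbb R\cup\{\infty\}$ we define
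$$\mathcal L_sf(u)=\rho\,\mathbf E\big[M^\#(u)^sf(Mu)\big]. \tag{2.5}$$
Let $\Lambda(s)$ be the leading eigenvalue of $\mathcal L_s$, and put
$$\lambda=\Lambda(1/2),\qquad\sigma^2=(\log\Lambda)''(1/2).$$
Let $\varepsilon$ be the smallest median of $\operatorname{Im}g(z)$ under $\mathbf P_\infty$, and let $L=\log(1/\varepsilon)$.

**Theorem 2.3.** *Fix $\rho$. Consider a sequence of parameters along which $\eta\to0$ and $\lambda\to\lambda_*$. Assume that $E$ converges in $(0,\infty)$ in model W, or that $(E,\gamma)$ converges in $\mathbb R\times(0,\infty)$ in model A.*

*(a) If $\lambda_*<1$, then $\varepsilon\asymp\eta$.*

*(b) If $\lambda_*>1$, then $\liminf\varepsilon>0$.*

*(c) If $\lambda_*=1$, then $\varepsilon\to0$. If in addition $\varepsilon/\eta\to\infty$, then*
$$(\lambda-1)L^2/\sigma^2\longrightarrow\pi^2/2. \tag{2.6}$$

The operator (2.5), its symmetry $s\leftrightarrow1-s$ and the criterion $\lambda=1$ go back to [AAT]. Parts (a) and (b) are analogues of the criteria of [AW]. The new statement is (c). It says that $L\sim\pi/\theta_c$, where $\Lambda(\frac12+i\theta_c)=1$, in agreement with the prediction of [MF, TM].

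A similar rule governs fronts with a cutoff [BD] and killed branching random walks [GHS]; the analogy is discussed in [MG]. Our problem has no imposed cutoff. We let $M$ act on the hyperbolic plane, where the eigenfunctions of the resulting random walk already satisfy the correct boundary condition. Testing (2.4) against them gives an exact identity, and (2.6) is read off from its zeros. The use of Cauchy averaging to pass from the complex recursion to a real one appears in [MD]. The analysis of random walks on Lie groups through the principal series is due to Bougerol [Bg].

## 3. Real recursion and hyperbolic eigenfunctions

In Sections 3–5 we fix $\rho$. Constants are uniform for $0<\eta\le1$ and for $E$ or $(E,\gamma)$ in a compact subset of the range in Theorem 2.3. We write $\Gamma=\Gamma_o$, and $Y_1,\dots,Y_N$ for the terms of (2.4) at the root. In both models
$$\mathbf E\sum_jf(Y_j,\Gamma-Y_j)=\rho\,\mathbf Ef(Y,\hat\Gamma), \tag{3.1}$$
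where $Y$ and $\hat\Gamma$ are independent.

### 3.1. A priori bounds

**Lemma 3.1.** *We have $\mathbf P(|\Gamma|>t)+\mathbf P(|\Gamma|<1/t)\le C/t$. Apart from an atom at 1 in model W, the law of $V$ has a density bounded by $C/(1+t^2)$. In model A the derivative of this density obeys the same bound.*

*The laws of $(V,\beta)$ have a compact closure $\mathfrak M$ in total variation. For every law in $\mathfrak M$, the support of $V$ is $\mathbb R$.*

It follows that
$$\mathbf E\,\frac{1+|\zeta|^2}{1+|V+\zeta|^2}\le C,\qquad\zeta\in\mathbb C. \tag{3.2}$$
Indeed, the fraction is bounded unless $|\zeta|\ge4$ and $|V|\ge|\zeta|/2$, and there the density of $V$ is at most $C|\zeta|^{-2}$.

**Lemma 3.2.** *We have $c\eta\le\varepsilon\le C$. The variables $\operatorname{Im}g/\varepsilon$ are tight under $\mathbf P$, and their logarithms are tight under $\mathbf P_\infty$.*

### 3.2. The transfer operator

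**Lemma 3.3.** *The following holds uniformly over $\mathfrak M$, for $s$ in a complex neighborhood of $1/2$.*

*The operator $\mathcal L_s$ has a simple dominant eigenvalue $\Lambda(s)$, with a spectral gap and an eigenfunction $h_s$. Both $\Lambda(s)$ and $h_s$ are bounded and analytic in $s$. The functions $h_s$ are uniformly Hölder continuous, and $h:=h_{1/2}\ge c$. Moreover,*
$$\Lambda(s)=\Lambda(1-s),\qquad\sigma^2\ge c .$$
*As functions of the law, $\sigma$ is continuous and $\lambda$ is Hölder continuous with exponent $1/2$.*

In particular, $\lambda_\theta:=\Lambda(\frac12+i\theta)$ is real and even for small real $\theta$.

### 3.3. Eigenfunctions in the half-plane

For $\zeta\in\mathbb C_+$, let $\ell(\zeta)$ be the hyperbolic distance from $i$ to $\zeta$. Let $\zeta^*\in\hat{\mathbb R}$ be the endpoint of the geodesic ray from $i$ through $\zeta$. We call
$$y(\zeta)=\frac{\operatorname{Im}\zeta}{1+|\zeta|^2}=\frac1{2\cosh\ell(\zeta)}$$
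the *height* of $\zeta$. By Lemma 3.1, the tightness statements of Lemma 3.2 also hold for $y(\Gamma)$, $\operatorname{Im}\Gamma$ and $\operatorname{Im}Y$.

With $s=\frac12+i\theta$, define
$$F_\theta(\zeta)=\frac12\int_{\mathbb R}P(\zeta,t)^{1-s}\,h_s(t)\,\frac{dt}{1+t^2},\qquad P(\zeta,t)=\frac{(1+t^2)\operatorname{Im}\zeta}{|t-\zeta|^2}. \tag{3.3}$$
We write $\psi(t)=\sqrt t\,\log(2+1/t)$ and $\operatorname{sinc}t=\sin t/t$.

**Lemma 3.4.** *For small $\theta\ge0$ and all $\zeta\in\mathbb C_+$, we have $\rho\,\mathbf EF_\theta(M\zeta)=\lambda_\theta F_\theta(\zeta)$ and*
$$F_\theta(\zeta)=e^{-\ell/2}\big(h(\zeta^*)\,\ell\operatorname{sinc}(\theta\ell)+O(1)\big),\qquad\ell=\ell(\zeta). \tag{3.4}$$
*With $\nabla$ the hyperbolic gradient,*
$$|F_\theta|+|\nabla F_\theta|\le Ce^{-\ell/2}\big(1+\min\{\ell,1/\theta\}\big). \tag{3.5}$$
*Also $F_0\asymp\psi(y)$, and $F_\theta/F_0-\operatorname{sinc}(\theta\ell)\to0$ uniformly as $\theta\to0$.*

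Write $\Gamma=X+iI$ and $I_j=\operatorname{Im}Y_j$, so that $I=\eta'+\sum_jI_j$. With an independent standard Cauchy variable $\xi$, put
$$\zeta_j=X+\xi\,(I-\eta'-I_j)+iI_j .$$
By (3.1) and Lemma 3.4,
$$\mathbf E\sum_jF_\theta(\zeta_j)=\rho\,\mathbf EF_\theta(V-\beta/\Gamma)=\lambda_\theta\,\mathbf EF_\theta(\Gamma).$$
This gives our basic identity,
$$(\lambda_\theta-1)\,\mathbf EF_\theta(\Gamma)=\mathbf E\Delta_\theta,\qquad\Delta_\theta=\sum_jF_\theta(\zeta_j)-F_\theta(\Gamma). \tag{3.6}$$
The *defect* $\Delta_\theta$ contains all the nonlinearity of the problem.

### 3.4. Dependence on the parameter

Let $t$ denote $E$ in the setting of Theorem 2.1 and $\gamma$ in that of Theorem 2.2.

**Lemma 3.5.** *There exist $0\le t_0<t_c$ with the following properties.*

*(a) If $0<t\le t_0$, then $\liminf_{\eta\to0}\lambda>1$.*

*(b) If $t>t_0$, the law of $(V,\beta)$ converges in total variation as $\eta\to0$, locally uniformly at the rate $O(\eta^{1/2})$. The limit is continuous in $t$. Its eigenvalue $\bar\lambda(t)$ is of class $C^1$, with $\bar\lambda'<0$ and $\bar\lambda(t_c)=1$.*

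*In model W, $t_c=\rho\,\mathbf E|a|+O(1)$.*

Let $\sigma_c$ be the value of $\sigma$ for the limiting law at $t_c$. The constant of Theorems 2.1 and 2.2 is
$$C_*=\frac{\pi\sigma_c}{\sqrt{2|\bar\lambda'(t_c)|}}. \tag{3.7}$$

## 4. Proof of main results

Subsections 4.1–4.4 prove Theorem 2.3. We may pass to subsequences, so we assume that the law of $(V,\beta)$ converges in $\mathfrak M$.

### 4.1. Estimate of the defect from below

For real $t$, Cauchy's formula gives $\mathbf E_\xi(t-\zeta_j)^{-1}=(t-\Gamma+i\eta')^{-1}$. Hence $|t-\Gamma|^{-1}\le\mathbf E_\xi|t-\zeta_j|^{-1}$, and (3.3) yields
$$\sqrt{I_j/I}\;F_0(\Gamma)\le\mathbf E_\xi F_0(\zeta_j).$$
The same argument with $\zeta_0=X+\xi(I-\eta')+i\eta'$ gives $\sqrt{\eta'/I}\,F_0(\Gamma)\le C\psi(\eta)$. Therefore
$$\mathbf E\Delta_0+C\psi(\eta)\ \ge\ \mathbf E\Big[F_0(\Gamma)\Big(\frac{\sqrt{\eta'}+\sum_j\sqrt{I_j}}{\sqrt I}-1\Big)\Big].$$

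The integrand is nonnegative. With a fixed positive probability, two children of the root have infinite subtrees. By Lemmas 3.1 and 3.2, there is thus an event of probability at least $c$ on which two of the $I_j$ exceed $c\varepsilon$, while $I\le C\varepsilon$ and $|\Gamma|\le C$. We conclude that
$$(\lambda-1)\,\mathbf EF_0(\Gamma)=\mathbf E\Delta_0\ \ge\ c\,\psi(\varepsilon)-C\psi(\eta). \tag{4.1}$$

Note that $\psi(Kt)/\psi(t)\to\infty$ as $K\to\infty$, uniformly in $t$. If $\lambda\le1$, then (4.1) gives $\varepsilon\le C\eta$, which proves (a). If $\lambda\to1$, it gives $\varepsilon\to0$, because $F_0$ is bounded. If moreover $\varepsilon/\eta\to\infty$, then eventually
$$\lambda>1,\qquad\mathbf E\Delta_0\ge cL\sqrt\varepsilon. \tag{4.2}$$

### 4.2. Estimate of the tail of the height

Assume that $\varepsilon\to0$, and put $T(r)=\mathbf P(y(\Gamma)\ge r)$. Let $M_1,M_2,\dots$ be independent maps with the limiting law, and let $S_k(u)=\log(M_k\cdots M_1)^\#(u)$.

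**Lemma 4.1.** *Suppose that $\rho^k\,\mathbf P(e^{S_k(u)}>\alpha)\ge2B$ for some $k$, $\alpha>0$, $B>0$ and all $u\in\hat{\mathbb R}$. Then there exist $r_0,p_0>0$ such that, eventually along the sequence,*
$$T(\alpha r)\ge B\min\{T(r),p_0\}\qquad\text{for all }0<r\le r_0 .$$

*Proof.* Let $\hat M$ be the composition of $k$ independent maps $\zeta\mapsto\hat\Gamma-\beta/\zeta$. Since $\operatorname{Im}\hat\Gamma\ge0$, we have $y(\hat M\zeta)\ge\hat M^\#(\zeta)\,y(\zeta)$. Since $\operatorname{Im}\hat\Gamma\to0$ in probability, $\hat M$ converges in law to $M_k\cdots M_1$.

The spherical derivative is jointly continuous in the map and in the point of the Riemann sphere. By compactness, there is $\delta>0$ such that eventually $\rho^k\mathbf P(\hat M^\#(\zeta)>\alpha)\ge3B/2$ whenever $y(\zeta)\le\delta$. For $y(\zeta)>\delta$ we use the tightness of $\hat M$ and the bound $\rho^k\ge2B$. For small $r_0$, the two cases together give
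$$\rho^k\,\mathbf P\big(y(\hat M\zeta)\ge\alpha r\big)\ge3B/2\qquad\text{if }r\le r_0\text{ and }y(\zeta)\ge r .$$

Mark the vertices $x$ of generation $k$ with $y(\Gamma_x)\ge r$. Thin the marks independently, so that each vertex is marked with probability $p=\min\{T(r),p_0\}$. Let $Z$ be the number of marks, and let $\mathcal A=\{y(\Gamma)\ge\alpha r\}$. Applying (3.1) $k$ times, we get $\mathbf E[Z1_{\mathcal A}]\ge3Bp/2$. On the other hand, $Z1_{\mathcal A}\le1_{\mathcal A}+Z(Z-1)$ and $\mathbf EZ(Z-1)\le C_kp^2$. It remains to take $p_0\le B/(2C_k)$. $\square$

To verify the hypothesis, we tilt the law of $M_1,\dots,M_k$ by the density
$$(\rho/\lambda_*)^k\,e^{S_k/2}\,h(M_k\cdots M_1u)/h(u).$$
The characteristic function of $S_k$ becomes $\mathcal L_{1/2+i\theta}^kh(u)/(\lambda_*^kh(u))$. By Lemma 3.3, and since $\Lambda'(1/2)=0$, the tilted law of $S_k/\sqrt k$ tends to a nondegenerate centered Gaussian law, uniformly in $u$. Hence, for fixed $x_1<x_2$ and large $k$,
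$$\rho^k\,\mathbf P\big(x_1\sqrt k<S_k(u)<x_2\sqrt k\big)\ge c(x_1,x_2)\,\lambda_*^k\,e^{-x_2\sqrt k/2}. \tag{4.3}$$

If $\lambda_*>1$, we take $(x_1,x_2)=(1,2)$, and Lemma 4.1 applies with $\alpha=B=2$. Starting from $T(c\varepsilon)\ge c$ and iterating, we find that $T(r_0)$ stays bounded below. This contradicts $\varepsilon\to0$, so (b) is proved.

If $\lambda_*=1$, we take $(x_1,x_2)=(-1,-0.95)$, and Lemma 4.1 applies with $\alpha=e^{-\sqrt k}$ and $B=\alpha^{-0.45}$. Choose $K$ with $T(K\varepsilon)<p_0$. Then $T(r)\le\alpha^{0.45}T(\alpha r)$ for $K\varepsilon\le r\le r_0$. Since heights do not exceed $1/2$, iteration gives
$$T(r)\le C(\varepsilon/r)^{0.45},\qquad r>0. \tag{4.4}$$
Now $I=y(\Gamma)(1+|\Gamma|^2)$, so (4.4) and Lemma 3.1 give $\mathbf P(I>t\varepsilon)\le Ct^{-0.225}$. As $\operatorname{Im}\hat\Gamma$ is stochastically dominated by $I$, we obtain
$$\mathbf E(\operatorname{Im}\hat\Gamma/\varepsilon)^{1/5}\le C. \tag{4.5}$$

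### 4.3. Asymptotics of the defect

From now on $\lambda_*=1$ and $\varepsilon/\eta\to\infty$.

**Lemma 4.2.** *For any sequence $\theta\to0$, $\theta\ge0$,*
$$\frac{\mathbf E\Delta_\theta}{\mathbf E\Delta_0}=\operatorname{sinc}(\theta L)+o\Big(\frac1{1+\theta L}\Big). \tag{4.6}$$

*Proof.* Put $m=\min\{L,1/\theta\}$, so that $m\to\infty$. We first show that $\Delta_\theta/(m\sqrt\varepsilon)$ is uniformly integrable.

Let $U(\zeta)=(1+y(\zeta)/\varepsilon)^{1/2}$. Since $\min\{\ell,1/\theta\}\le m+(\ell-L)_+$, estimate (3.5) gives $|F_\theta|+|\nabla F_\theta|\le Cm\sqrt\varepsilon\,U$. Define
$$\chi_j=\min\{1,\ (1+|\xi|)(I-I_j)/I_j\}.$$
If $\chi_j<1$, then $I_j>I/2$, so this happens for at most one $j$. For that $j$, the hyperbolic distance from $\zeta_j$ to $\Gamma$ is at most $\chi_j$. With $\mathcal B$ the event that all the $\chi_j$ equal 1, it follows that
$$|\Delta_\theta|\le Cm\sqrt\varepsilon\Big(\sum_j\chi_jU(\zeta_j)+U(\Gamma)1_{\mathcal B}\Big). \tag{4.7}$$

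Let $r=1.05$. We claim that
$$\mathbf E\sum_j\chi_j^{r/2}U(\zeta_j)^r\le C. \tag{4.8}$$
By (3.1) and the inequality $\operatorname{Im}Y\ge y(Y)$, the left side is at most $\rho\,\mathbf E[\chi^{r/2}U(V+Y)^r]$, where
$$\chi=\min\{1,\ (1+|\xi|)\operatorname{Im}\hat\Gamma/y(Y)\}.$$
We have $y(V+Y)=R\,y(Y)$ with $R=(1+|Y|^2)/(1+|V+Y|^2)$. By (3.2) and (4.5),
$$\mathbf E[R\mid Y]\le C,\qquad\mathbf E[\chi\mid Y]\le C(\varepsilon/y(Y))^{1/5}.$$
Hölder's inequality gives $\mathbf E[(R\chi)^{r/2}\mid Y]\le C\,\mathbf E[\chi\mid Y]^{1-r/2}$. Since $r/2-(1-r/2)/5=0.43$, the left side of (4.8) is at most
$$C+C\,\mathbf E\big(y(Y)/\varepsilon\big)^{0.43}.$$
This is bounded by (4.4), because $y(Y)\asymp y(\Gamma)$ in law. The claim follows.

For $Z_j=\chi_jU(\zeta_j)$ and any $K$, we have $\sum_jZ_j\le KN+K^{1-r}\sum_jZ_j^r$. So (4.8) makes the sum in (4.7) uniformly integrable.

For the last term of (4.7), note that $y(\Gamma)\le\eta'+2\sum_jy(\zeta_j)$ whenever $|\xi|\le1$. Also $\mathbf P_\xi(\mathcal B)\le C\min\{1,(I-I_j)/I_j\}$ for each $j$. Hence
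$$\mathbf E_\xi\big[U(\Gamma)^r1_{\mathcal B}\big]\le C+C\,\mathbf E_\xi\sum_j\chi_jU(\zeta_j)^r .$$
By (4.8) this term is bounded in $L^r$, and uniform integrability is proved.

Next, the variables $N$, $X$, $\xi$ and $I/\varepsilon$ are tight. Consider an event on which they are bounded, and let $\zeta$ be $\Gamma$ or one of the $\zeta_j$. Then
$$\zeta^*=X+o(1),\qquad e^{-\ell}=\frac{(1+o(1))\operatorname{Im}\zeta}{1+X^2},\qquad e^{-\ell/2}(1+|\ell-L|)=O(\sqrt\varepsilon).$$
Since $|\sin\theta\ell-\sin\theta L|\le\theta|\ell-L|$, formula (3.4) gives on this event
$$\Delta_\theta=L\operatorname{sinc}(\theta L)\,\frac{h(X)}{\sqrt{1+X^2}}\Big(\sum_j\sqrt{I_j}-\sqrt I\Big)+o(m\sqrt\varepsilon).$$

Both parts of the argument apply to $\theta=0$ as well, and $L|\operatorname{sinc}(\theta L)|\le m$. Thus
$$\big(\Delta_\theta-\operatorname{sinc}(\theta L)\Delta_0\big)/(m\sqrt\varepsilon)$$
is uniformly integrable and tends to zero in probability. Its mean tends to zero, and (4.6) follows from (4.2). $\square$

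### 4.4. End of the proof of Theorem 2.3

The eigenvalue $\lambda_\theta$ is an analytic function of $\theta^2$, with derivative $-\sigma^2/2+o(1)$ as $\theta\to0$ and $\lambda\to1$. Since $\lambda>1$, the equation $\lambda_\theta=1$ has a small root $\theta_c>0$, and
$$\theta_c^2\sim\frac{2(\lambda-1)}{\sigma^2},\qquad\frac{\lambda_\theta-1}{\lambda-1}=(1+o(1))\Big(1-\frac{\theta^2}{\theta_c^2}\Big).$$
We have to prove that $\Omega:=\theta_cL\to\pi$.

Let $\mathbf P^*$ be the law of $\Gamma$ weighted by $F_0(\Gamma)$. By Lemma 3.4,
$$\Psi(\theta):=\frac{\mathbf EF_\theta(\Gamma)}{\mathbf EF_0(\Gamma)}=\mathbf E^*\operatorname{sinc}(\theta\ell)+o(1).$$
Dividing (3.6) by its value at $\theta=0$ and using (4.6), we obtain
$$\Big(1-\frac{\theta^2}{\theta_c^2}\Big)\Psi(\theta)=\operatorname{sinc}(\theta L)+o\Big(\frac1{1+\theta L}\Big). \tag{4.9}$$

We have $\mathbf EF_0\ge cL\sqrt\varepsilon$, while $F_0=O(L\varepsilon^{(1+\delta)/2})$ on $\{\ell\ge(1+\delta)L\}$. So, along a subsequence, $\ell/L$ converges in law under $\mathbf P^*$ to a variable $\vartheta\in[0,1]$, and $\Omega\to\Omega_\infty\in[0,\infty]$.

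If $\Omega_\infty<\pi$, then (4.9) at $\theta=\theta_c$ gives $\operatorname{sinc}\Omega_\infty=0$, which is false.

If $\Omega_\infty>\pi$, then (4.9) at $\theta=\pi/L$ gives $\mathbf E\operatorname{sinc}(\pi\vartheta)=0$. Hence $\vartheta=1$ almost surely. There are two cases.

- If $\Omega_\infty$ is finite, (4.9) at $\theta=1/L$ gives $1-\Omega_\infty^{-2}=1$, which is false.
- If $\Omega_\infty=\infty$, choose $\theta$ with $\sin\theta L=1$ and $|\theta L-\Omega|\le\pi$. Then $\theta\to0$, $\Psi(\theta)\to0$ and $1-\theta^2/\theta_c^2=O(1/\Omega)$. The left side of (4.9) is $o(1/\Omega)$, while the right side is equivalent to $1/\Omega$. This is again a contradiction.

Thus $\Omega_\infty=\pi$, and (2.6) follows. $\square$

### 4.5. Proof of Theorem 2.1 and Theorem 2.2

By Lemma 3.2, it suffices to prove the corresponding statements for $\varepsilon$. Statement (i) follows from Lemma 3.5 and Theorem 2.3(b).

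Suppose that $t\to t_c$, $\eta\to0$ and $\varepsilon/\eta\to\infty$. By Lemmas 3.3 and 3.5, $\lambda=\bar\lambda(t)+O(\eta^{1/4})$. Since eventually $L\le\log(1/\eta)$, we have $\eta^{1/4}L^2\to0$. Therefore (2.6) and (3.7) give
$$(t_c-t)L^2\longrightarrow C_*^2. \tag{4.10}$$

If (ii) failed, we would have $\varepsilon/\eta\to\infty$ along a sequence with $\eta\to0$ and bounded $t\ge t_c$. Theorem 2.3(a) forces $t\to t_c$, and then (4.10) is impossible.

For (iii), we may assume that $\varepsilon/\eta$ either tends to infinity or stays bounded. In the first case, (2.2) follows from (4.10) and $L\le\log(1/\eta)$.

In the second case $L\sim\log(1/\eta)$, and we must show that
$$\limsup\sqrt{(t_c-t)_+}\,\log(1/\eta)\le C_*. \tag{4.11}$$
We may assume that $t<t_c$. Put $K=\log(1/\eta)$. By Harnack's inequality, halving $\eta$ changes $\varepsilon$ by a factor of at most 2. By (i), repeated halving at fixed $t$ sends $\varepsilon/\eta$ to infinity. So there is $\tilde\eta\le\eta$ at which $K\le\tilde\varepsilon/\tilde\eta\le4K$. Formula (4.10) applies to the new sequence, and $\tilde L\ge\log(1/\eta)-\log4K$. This gives (4.11).

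Finally, (2.3) follows from (i) and (iii) if we let $\eta$ decrease fast enough as $E\uparrow E_c$. $\square$

## 5. Auxiliary statements

### 5.1. Proof of Lemma 3.1

For $\operatorname{Im}\zeta\ge0$, let $\mathcal C_\zeta$ be the law of $\operatorname{Re}\zeta+\xi\operatorname{Im}\zeta$. We have $\mathcal C_\zeta*\mathcal C_{\zeta'}=\mathcal C_{\zeta+\zeta'}$, and the map $u\mapsto-\beta/u$ sends $\mathcal C_\zeta$ to $\mathcal C_{-\beta/\zeta}$. Let $p$ be the density of $\mathbf E\,\mathcal C_Y$, and let $Y_j'$ be independent with this density. Then (2.4) gives the real recursion
$$Y'\overset d=-\beta/\tilde V,\qquad\tilde V=v+\eta'\xi+\sum_{j\le N}Y'_j,\qquad V\overset d=v+\sum_{j\le\hat N}Y'_j. \tag{5.1}$$

We use the following rule. If $k$ independent variables have densities at most $\phi(|t|)$, with $\phi$ decreasing, then their sum has density at most $k\phi(|t|/k)$. This holds because one of the summands has modulus at least $|t|/k$.

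In model W, let $q$ be the density of $\beta$. Then
$$p(t)=\mathbf E\big[|\tilde V|\,q(-t\tilde V)\big]\le C|t|^{-1}\,\mathbf P\big(c\le|t\tilde V|\le C\big). \tag{5.2}$$
In particular $p(t)\le C/|t|$. By the rule, $\tilde V-1$ has density at most $C/|t|$. So the density of $\tilde V$ is bounded near zero, and (5.2) gives $p(t)\le C/t^2$. By the rule again, $\tilde V-1$ has density at most $C/t^2$, and (5.2) gives $p\le C$.

In model A, the density of $\tilde V$ is bounded because that of $v$ is. Hence $p(t)\le C/t^2$. The rule then bounds the density of $\tilde V$ by $C/t^2$, and again $p\le C$.

In both models, therefore, $p(t)\le C/(1+t^2)$. The bounds on $V$ follow from (5.1). The bounds on $|\Gamma|$ follow because $\mathcal C_\zeta$ gives probability at least $1/2$ to each of the sets $\{|t|\le2|\zeta|\}$ and $\{|t|\ge|\zeta|/2\}$.

In model A, compactness follows from the bound on the derivative, and full support from $f>0$. In model W, (5.2) gives $|p'(t)|\le C/t^2$, so the densities $p$ are relatively compact in $L^1$. Full support is clear when $\eta>0$.

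A limit law with $\eta=0$ satisfies (5.1) with $\tilde V=V$. The support $S$ of $V-1$ is then a closed additive semigroup. It contains $0$, and it contains $-\beta/(1+t)$ for $t\in S\setminus\{-1\}$ and $\beta\in\operatorname{supp}q$. Thus it contains $-k\beta$ and $\beta/(k\beta-1)$ for all large $k$. A closed semigroup with a negative element and arbitrarily small positive elements equals $\mathbb R$. $\square$

### 5.2. Proof of Lemma 3.2

The bounds on $\varepsilon$ follow from $\eta|g|^2\le\operatorname{Im}g\le|g|$ and Lemma 3.1.

Fix $p_0,\delta>0$, and suppose that $\mathbf P(\operatorname{Im}g\ge r)\ge p_0$. On an infinite tree the sizes of the generations tend to infinity. So there is $k=k(p_0,\delta)$ such that, with $\mathbf P_\infty$-probability at least $1-\delta$, some vertex $x$ of generation $k$ has $\operatorname{Im}g_x\ge r$.

By Lemma 3.1, with the same probability all the $|g_x|$ in the first $k$ generations exceed a constant. For a child $x'$ of $x$ we have $\operatorname{Im}g_x\ge c|g_x|^2\operatorname{Im}g_{x'}$. Hence there is $K=K(p_0,\delta)$ such that
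$$\mathbf P_\infty(\operatorname{Im}g\ge r/K)\ge1-2\delta .$$
Taking $r=\varepsilon$ gives tightness from below. Taking $\delta<1/4$ shows that $r\le K\varepsilon$, which is tightness from above. $\square$

### 5.3. Proof of Lemma 3.3

By (3.2), $\mathbf EM^\#(u)\le C$. Thus $\mathcal L_s$ is bounded and analytic for $0<\operatorname{Re}s<1$. By Hölder's inequality, it depends on the law in $\mathfrak M$ in a Hölder manner, with exponent $1-\operatorname{Re}s$.

*Smoothing.* Let $|s-\frac12|\le\frac14$, $\|f\|_\infty\le1$ and $f_k=\mathcal L_s^kf$. We have
$$f_1(u)=\rho(1+u^{-2})^s\,\mathbf E\big[\beta^s\phi(\beta/u)\big],\qquad\phi(t)=\mathbf E\,\frac{f(V-t)}{(1+(V-t)^2)^s}.$$
By (3.2), $|\phi(t)|\le C(1+t^2)^{-\operatorname{Re}s}$. When we differentiate in $u$, we place the derivative on the density of $\beta$ in model W and on that of $V$ in model A. This gives
$$|f_k'(u)|\le C(|u|^{-1}+u^{-2}),\qquad k=1,2,3. \tag{5.3}$$

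If $\phi$ is built from $f_1$ or $f_2$, then (5.3) gives
$$|\phi(t)-\phi(0)|\le C\,\mathbf E\min\{1,|t|(1+V^{-2})\}\le C|t|^{1/2}.$$
So $|f_k(u)-f_k(\infty)|\le C|u|^{-1/2}$ for $k=2,3$.

Now let $u$ be small. On the event $|V|\le|u|^{-1/2}$, we have $|Mu|\ge c/|u|$ and $M^\#(u)=M^\#(0)(1+O(|u|^{1/2}))$. The complementary event has probability $O(|u|^{1/2})$, so it contributes $O(|u|^{1/8})$ by Hölder's inequality. Thus $|f_3(u)-f_3(0)|\le C|u|^{1/8}$.

These bounds at $0$ and $\infty$, together with (5.3), show that $f_3$ is uniformly Hölder on $\hat{\mathbb R}$, with exponent $1/17$. In particular $\mathcal L_s^3$ is compact.

*The leading eigenvalue.* Let $s$ be real and let $f\ge0$ be non-zero. Since $V$ has full support, $\mathcal L_sf(u)>0$ for $u\ne0$. Also $\mathcal L_sf(0)$ is a positive multiple of $f(\infty)$. Hence $\mathcal L_s^2f>0$ everywhere.

By the Krein–Rutman theorem, the spectral radius is a simple dominant eigenvalue with a positive eigenfunction. Analytic perturbation theory and the compactness of $\mathfrak M$ give the uniform statements and the continuity in the law. The functions $h_s=\Lambda(s)^{-3}\mathcal L_s^3h_s$ are uniformly Hölder.

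*Symmetry.* Let $[u,t]$ denote the chordal distance, so that $[Mu,Mt]^2=M^\#(u)M^\#(t)[u,t]^2$. For real $s>1/2$, the function
$$\tilde h(u)=\int[u,t]^{-2(1-s)}h_s(t)\,\frac{dt}{1+t^2}$$
is positive and continuous. The substitution $t\mapsto Mt$ gives $\mathcal L_{1-s}\tilde h=\Lambda(s)\tilde h$. Therefore $\Lambda(1-s)=\Lambda(s)$.

*Variance.* Consider the stationary Markov chain $(u_k)$ with transition operator $f\mapsto\mathcal L_{1/2}(hf)/(\lambda h)$. We differentiate the identity $\mathcal L_sh_s/(\Lambda(s)h_s)=1$ twice at $s=1/2$ and average. This gives
$$\sigma^2=\mathbf E\big(\log M^\#(u_0)+\dot h(u_1)-\dot h(u_0)\big)^2,$$
where the expectation is over this chain and $\dot h=\partial_s\log h_s|_{s=1/2}$ is bounded. For every $u_0\ne0$, the variable $\log M^\#(u_0)$ is unbounded, since $V$ is. The chain cannot stay at $0$, so $\sigma>0$. Compactness makes the bound uniform. $\square$

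### 5.4. Proof of Lemma 3.4

We have $P(M\zeta,Mt)\,M^\#(t)=P(\zeta,t)$. Substituting $t\mapsto Mt$ in (3.3) and using $\mathcal L_sh_s=\Lambda(s)h_s$, we get the eigenvalue equation.

To prove (3.4), we apply a hyperbolic rotation about $i$, which preserves $dt/(1+t^2)$ and the Hölder norms. So we may assume that $\zeta=ir$, with $r=e^{-\ell}$ and $\zeta^*=0$. Then
$$F_\theta(ir)=\frac{r^{1-s}}2\int\frac{(1+t^2)^{-s}h_s(t)}{(t^2+r^2)^{1-s}}\,dt=r^{1/2-i\theta}\Big(h_s(0)\int_r^1t^{-1+2i\theta}dt+O(1)\Big).$$
Indeed, the ranges $|t|<r$ and $|t|>1$ contribute $O(1)$. In between, the relative errors $O(r^2/t^2)$ and $O(|t|^{1/17})$ are integrable against $dt/|t|$. Since
$$r^{-i\theta}\int_r^1t^{-1+2i\theta}dt=\frac{\sin\theta\ell}{\theta},\qquad h_s=h+O(\theta),$$
we obtain (3.4).

The function $F_\theta$ is an eigenfunction of the hyperbolic Laplacian with a bounded eigenvalue. So its gradient is bounded by a constant times its supremum on a unit ball, which gives (3.5). The estimate $F_0\asymp\psi(y)$ follows from (3.4) and $h\asymp1$. The last assertion follows from (3.4) for large $\ell$, and from (3.3) for bounded $\ell$. $\square$

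## 6. Transversality at the mobility edge

Here we prove Lemma 3.5. In Subsections 6.1–6.3 we consider model W. Unless stated otherwise, constants there depend on the law of $a$ but not on $\rho$ or $E$.

### 6.1. Small and moderate energies

Fix $E>0$, and suppose that a limit law at $\eta=0$ has $\lambda\le1$. By (5.1), the variable $W=EV$ satisfies
$$W\overset d=E-\sum_{j\le N}a_j^2/W_j .$$
The map $M$ is conjugate to $u\mapsto W-a^2/u$, whose spherical derivative is at least $c(1+|W|)^{-2}$. Conjugation does not change the growth rate $\lambda$ of $\mathcal L_{1/2}^k1$. Therefore
$$\rho\,\mathbf P(|W|\le R)\le C(1+R),\qquad R>0. \tag{6.1}$$

It follows that $\rho\,\mathbf P(|a^2/W|\ge t)\le C(1+1/t)$. So the number of summands $a_j^2/W_j$ of modulus at least 1 is Poisson with bounded mean. The moduli of the other summands have expected sum at most $C\log\rho$. Hence $\mathbf P(|W|\le E+C\log\rho)\ge c$, and (6.1) gives $\rho\le C(E+\log\rho)$.

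For large $\rho$, this proves Lemma 3.5(a) with $t_0=c_0\rho$, where we may take $c_0<\mathbf E|a|/2$.

### 6.2. The real recursion at large energies

Let $E_0\ge c_0\rho/2$ be large. Put $\kappa=E_0^{-2}$ and $E=E_0e^\tau$, with $|\tau|\le0.01$. Let $q_\tau$ be the density of $\beta$. For a probability density $p$, let $w[p]$ be the law of $V=1+\sum_{j\le N}Y_j'$, where the $Y_j'$ have density $p$. The recursion (5.1) at $\eta=0$ reads $p=\Phi_\tau(p)$, where
$$\Phi_\tau(p)(x)=\int|t|\,q_\tau(-xt)\,w[p](dt).$$

We use the norm $\|f\|=\sup_x|f(x)|(\kappa^2+x^2)/\kappa$, for which $\|f_1*f_2\|\le C\|f_1\|\|f_2\|$. The corresponding test functions are
$$\varphi_x(t)=\kappa^{-1}(\kappa^2+x^2)\,|t|\,q_\tau(-xt).$$
Uniformly in $x$, they have the following properties:

- $\int|\varphi_x(t)|(1+t^2)^{-1}dt\le C$;
- $|\varphi_x|+|\varphi_x'|\le C$ on $[\frac12,\frac32]$;
- $\varphi_x=0$ on $[\frac34,\frac54]$ if $x\notin Q:=[-2b_+\kappa,-b_-\kappa/2]$.

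Their derivatives in $\tau$ have the same properties.

Let $K$ be a large absolute constant, fixed in Subsection 6.3. Let $\mathcal S$ be the closed convex set of probability densities such that
$$p\le C_1/\kappa\ \text{ on }Q,\qquad p(x)\le E_0^{-K}\kappa/(\kappa^2+x^2)\ \text{ off }Q .$$

*Invariance.* For $p\in\mathcal S$, write $V=1+S_1+S_2$, where $S_1$ collects the summands lying in $Q$. The law of $S_2$ is bounded by
$$\sum_{k\ge0}\frac{(\pi\rho E_0^{-K})^k}{k!}\,\mathcal C_{ik\kappa}.$$
For $|t|\ge1/8$, the Poisson tail bound shows that both $\mathbf P(|S_1|\ge|t|)$ and the density of $S_1$ at $t$ are at most $C\kappa^{-1}e^{-c|t|/\kappa}$. So the density of $V$ satisfies
$$w[p](t)\le C\rho\kappa E_0^{-K}/(1+t^2),\qquad|t-1|\ge1/4. \tag{6.2}$$
Since $\rho\kappa=O(1/E_0)$, the image $\Phi_\tau(p)$ obeys the required bound off $Q$. On $Q$ we always have $\Phi_\tau(p)\le C/\kappa$, which fixes $C_1$. Thus $\Phi_\tau$ maps $\mathcal S$ into itself.

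*Contraction.* Let $\int f=0$ and $\|f\|\le1$. For $|v-1|\le1/4$, the properties of $\varphi_x$ give
$$\Big|\int\varphi_x(v+t)f(t)\,dt\Big|=\Big|\int\big(\varphi_x(v+t)-\varphi_x(v)\big)f(t)\,dt\Big|\le C\kappa\log(1/\kappa).$$
By (6.2), the other values of $v$ contribute at most $C\kappa$ to $\int\varphi_x\,d(f*w[p])$.

The map $p\mapsto w[p]$ is analytic, and its $k$-th derivative is $\rho^kf_1*\dots*f_k*w[p]$. Consequently, on $\mathcal S$ and in directions of zero mass,
$$\|\partial_\tau^j\Phi_\tau\|\le C,\qquad\|\partial_\tau^jD^k\Phi_\tau\|\le C\rho^k\kappa\log(1/\kappa),\qquad k\ge1,\ \ j+k\le3 .$$
In particular $\Phi_\tau$ is a contraction of $\mathcal S$. Its fixed point $p_\tau$ is smooth in $\tau$ by the implicit function theorem. Differentiating the equation gives $\|\partial_\tau^kp_\tau\|\le CE_0^{k-1}$ for $k=1,2,3$. For $w_\tau=w[p_\tau]$ we get
$$\|\partial_\tau^kw_\tau\|_{TV}\le CE_0^k,\qquad k\le3. \tag{6.3}$$

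*Concentration.* Put $d=E_0^{-7/5}$. Let $v_0$ be the value of $1+\mathbf ES_1$ at $\tau=0$, so that $v_0=1+O(1/E_0)$. For $|\tau|\le1/E_0$, this mean moves by $O(\kappa)$. Bernstein's inequality for $S_1$, together with $\mathbf P(S_2\ne0)\le CE_0^{1-K}$, gives
$$w_\tau\{t:|t-v_0|>d\}\le CE_0^{1-K},\qquad|\tau|\le1/E_0. \tag{6.4}$$

*Identification of the fixed point.* Let $g^{(k)}$ be the Green function of the tree cut at depth $k$. At real energy $E$, the law of $a^2g^{(k)}(E)/E$ is the $k$-th iterate of the law of $-\beta$, which lies in $\mathcal S$. So the laws $\nu_E^{(k)}$ of $a^2g^{(k)}(E)$ converge in total variation to the dilation $\nu_E$ of $p_\tau$ by $E$. The limit is locally Lipschitz in $E$, because it is a multiplicative convolution with a smooth density and $p_\tau$ is smooth in $\tau$.

A rational function that preserves $\mathbb C_+$ and is real on the axis sends $\mathcal C_z$ to the Cauchy law with the image parameter. Hence
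$$\mathbf E\,\mathcal C_{a^2g^{(k)}(z)}=\int\nu^{(k)}_{E'}\,\mathcal C_z(dE').$$
Since $g^{(k)}(z)\to g(z)$, we obtain
$$\big\|\mathbf E\,\mathcal C_{a^2g(E+i\eta)}-\nu_E\big\|_{TV}\le\int\min\{2,C|E'-E|\}\,\mathcal C_z(dE')=O(\eta^{1/2}),$$
with constants locally uniform in $E$ at fixed $\rho$. By (5.1), this proves the convergence statement of Lemma 3.5(b), with limit $w_\tau\otimes q_\tau$.

### 6.3. The two leading eigenvalues

Let $\phi_\tau(x)=\sqrt x\,q_\tau(x)/\mathbf E\sqrt\beta$. Consider the operator $\mathcal K_\tau$ on $L^2(\mathbb R)$ with kernel
$$\mathcal K_\tau(u,t)=\int\phi_\tau\big(u(v-t)\big)\,w_\tau(dv). \tag{6.5}$$
By (2.5), the positive function $h(u)/\sqrt{1+u^2}$ is an eigenfunction of $\mathcal K_\tau$. Its eigenvalue $r_1$ satisfies
$$\bar\lambda(E)=\rho\,\mathbf E|a|\,r_1/E. \tag{6.6}$$
It will turn out that a second eigenvalue lies close to $r_1$, so we treat the two together.

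Let $\tilde w_\tau$ and $\tilde\phi_\tau$ be the Taylor polynomials of degree two of $w_\tau$ and $\phi_\tau$ at $\tau=0$. We consider them for complex $|\tau|\le1/E_0$. Both have total mass 1, and
$$\|\tilde w_\tau\|_{TV}\le C,\qquad|\tilde\phi_\tau|\le C/\kappa,\qquad|\tilde\phi_\tau'|\le C/\kappa^2 .$$
Interpolation between (6.3) and (6.4) shows that the variation of $\tilde w_\tau$ outside $[v_0-d,v_0+d]$ is $O(E_0^{-(K-1)/3})$. Let $\tilde{\mathcal K}_\tau$ be defined by (6.5) with these data.

**Lemma 6.1.** *The spectrum of $\tilde{\mathcal K}_\tau$ in $\{|r|\ge1/2\}$ consists of two eigenvalues, counted with multiplicity. Both equal $1/v_0+O(d)$.*

*Proof.* We first restrict $\tilde w_\tau$ to $[v_0-d,v_0+d]$. Partition $\mathbb R$ into
$$J_0=\{|u-v_0|\le2d\},\qquad J_1=\{|u|\ge\tfrac12\}\setminus J_0,$$
$$J_2=\{4b_+\kappa\le|u|<\tfrac12\},\qquad J_3=\{|u|<4b_+\kappa\}.$$
The maps $u\mapsto v-\beta/u$ send $J_0\cup J_1$ into $J_0$, and $J_2$ into $J_0\cup J_1$. So the operator is block triangular, and its only non-zero diagonal blocks are those of $J_0$ and $J_3$.

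On $J_0$ we replace $u$ by $v_0$ in (6.5). On $J_3$ we replace $v-t$ by $v_0$. Each replacement changes the block by $O(d)$ as an operator on $L^\infty(J_i)$. Each produces an operator of rank one, of bounded norm, with eigenvalue $1/v_0+O(d)$.

Thus each of the two blocks has exactly one eigenvalue in $\{|r|\ge1/2\}$. Its resolvent is $O(1/d)$ on the region
$$\{|r|\ge1/2,\ |r-1/v_0|\ge Cd\}.$$
The kernels are bounded by $C/\kappa$, so these blocks map $L^2(J_i)$ to $L^\infty(J_i)$ with norm $O(1/\kappa)$.

The map $f\mapsto\sqrt\beta\,|u|^{-1}f(v-\beta/u)$ is unitary. Hence a measure $w$ in (6.5) gives an operator of norm at most $CE_0\|w\|_{TV}$. This bounds the off-diagonal blocks. Therefore the $L^2$ resolvent of the triangular operator is $O(E_0^{C_2})$ on the above region, with an absolute exponent $C_2$ that does not depend on $K$.

The discarded part of $\tilde w_\tau$ has operator norm $O(E_0^{1-(K-1)/3})$. We fix $K$ so that this is $o(E_0^{-C_2})$. Restoring that part then creates no spectrum in the region and preserves the rank of the Riesz projection. $\square$

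At $\tau=0$ the kernel is positive almost everywhere, because $V$ has full support. For such an operator, a spectral radius that is an isolated eigenvalue of finite multiplicity is algebraically simple. It is also the only eigenvalue with a positive eigenfunction [Sch, Ch. V]. So $r_1$ is the larger of the two eigenvalues, and the other one, $r_2$, is real. Put
$$\mathfrak t=r_1+r_2,\qquad\mathfrak d=(r_1-r_2)^2>0 .$$

These symmetric functions depend analytically on the operator. By Lemma 6.1, along the family $\tilde{\mathcal K}_\tau$ we have $\mathfrak t=2/v_0+O(d)$ and $\mathfrak d=O(d^2)$ for complex $|\tau|\le1/E_0$. The families $\tilde{\mathcal K}_\tau$ and $\mathcal K_\tau$ agree to second order at $\tau=0$. Cauchy's estimates therefore give, for the true family,
$$|\mathfrak t'|\le CE_0^{-2/5},\qquad|\mathfrak d''|\le CE_0^{-4/5},\qquad0<\mathfrak d\le CE_0^{-14/5}.$$
Here derivatives are taken in $\log E$, and the bounds hold at every $E_0\ge c_0\rho/2$.

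We now use the positivity of $\mathfrak d$, as in Glaeser's inequality. Taylor's formula gives
$$0\le\mathfrak d+x\mathfrak d'+Cx^2E_0^{-4/5}$$
for small $x$. Taking $x=\pm E_0^{2/5}\sqrt{\mathfrak d}$, we get $|\mathfrak d'|\le CE_0^{-2/5}\sqrt{\mathfrak d}$. Since $r_1=(\mathfrak t+\sqrt{\mathfrak d})/2$, it follows that $|r_1'|\le CE_0^{-2/5}$. By (6.6), for $E\ge c_0\rho$,
$$\bar\lambda(E)=\frac{\rho\,\mathbf E|a|}{E}\big(1+O(E^{-1})\big),\qquad\frac{d\log\bar\lambda}{d\log E}=-1+O(E^{-2/5}).$$
This completes the proof of Lemma 3.5 for model W.

### 6.4. The Cauchy potential

We take $t_0=0$. Let $\mu(\gamma)$ be the positive root of $\mu=1/(\gamma+\rho\mu)$. Then $\mu'<0$ and $\mu(0)=\rho^{-1/2}$.

As in Lloyd's model, induction on the depth in (5.1) shows that $Y'$ is centered Cauchy of width $\mu(\gamma+\eta)$. So $V$ is centered Cauchy of width $b+O(\eta)$, where
$$b=\gamma+(\rho-1)\mu(\gamma)=\mu^{-1}-\mu .$$
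This gives the convergence statement. Also $db/d\gamma>0$, and $b\to\infty$ as $\gamma\to\infty$.

Let $\mathcal Jf(u)=|u|^{-1}f(-1/u)$, a self-adjoint unitary operator on $L^2(\mathbb R)$. Let $e^{-b|D|}$ denote convolution with $\mathcal C_{ib}$. By (2.5), $\bar\lambda/\rho$ is an eigenvalue, with a positive eigenfunction, of the self-adjoint operator
$$\mathcal B_b=e^{-b|D|/2}\,\mathcal J\,e^{-b|D|/2}.$$
We have $\mathcal J=\mathcal J1_{[-1,1]}+1_{[-1,1]}\mathcal J$, and $1_{[-1,1]}e^{-b|D|/2}$ has Hilbert–Schmidt norm $O(b^{-1/2})$. So $\mathcal B_b$ is compact, and its norm tends to zero as $b\to\infty$.

The kernel of $\mathcal B_b$ is positive, so $\bar\lambda/\rho$ is its largest eigenvalue and is simple. If $f$ is the normalized eigenfunction, then
$$d\bar\lambda/db=-\bar\lambda\,\langle f,|D|f\rangle<0 .$$

Finally, Cauchy's formula gives
$$\mathbf E\,\frac1{|u|\,|V-1/u+i\mu|}\ \ge\ \frac1{|iu(b+\mu)-1|}=\frac{\mu}{|u+i\mu|}.$$
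Thus $\bar\lambda\ge\rho\mu$, which tends to $\sqrt\rho>1$ as $\gamma\to0$. Hence $\bar\lambda$ crosses 1 exactly once, with a negative derivative. Lemma 3.5 is proved. $\square$

## 7. Discussion

We have shown that at fixed dilution the border of the extended states has an essential singularity. Relation (2.6) has the same form for all the disorder laws considered here. Only the numbers $\lambda$ and $\sigma$ depend on the model.

The proof also describes the large values of the height near the transition. Putting $\theta=x/L$ and $\Omega_\infty=\pi$ in (4.9), we find
$$\mathbf E\operatorname{sinc}(x\vartheta)=\frac{\operatorname{sinc}x}{1-x^2/\pi^2}.$$
Hence, under $\mathbf P^*$, the variable $\ell/L$ converges in law to the density $\pi u\sin\pi u$ on $[0,1]$. This is the profile familiar from fronts with a cutoff [BD].

Several questions remain open.

First, Theorem 2.3 holds for every $\rho>1$, but the exponent $1/2$ in the physical parameter requires $\bar\lambda'(t_c)\ne0$. We have proved this only in the settings of Theorems 2.1 and 2.2.

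Second, the smoothness of the weights is used in Lemmas 3.1, 3.3 and 3.5, and we also need the weights to stay away from zero. The critical behavior for Gaussian weights, and for the unweighted Erdős–Rényi graph, is not covered.

Third, the limit $n\to\infty$ is taken first throughout. Setting $\eta=1/n$ in (2.2) suggests that, for the finite matrix, the crossover between the two phases takes place at
$$E_c-E\approx C_*^2/(\log n)^2 .$$
We leave this as a conjecture.
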